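\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global injectivity with vanishing second gradient]{Global injectivity in planar Nonlinear Elasticity: penalty approximation with vanishing second gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the approximation of hyperelastic energies under the Ciarlet-Ne\v{c}as condition by penalized, regularized and discretized functionals, for which Kr\"omer and Valdman proved convergence with a fixed second-gradient term. In two dimensions, for polyconvex densities comparable to $|F|^p+(\det F)^{-q}$, we show that this term can be sent to zero or omitted. The functionals $\Gamma$-converge to the constrained first-gradient energy, with no relation between the mesh size and the other parameters, if $p>2$ and $q\geq p/(p-2)$. The condition on $q$ is sharp. The main step is the approximation of planar $W^{1,p}$-homeomorphisms by diffeomorphisms with convergence of the singular determinant term, which we obtain for all $p>1$ and $q>0$.
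\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In nonlinear elasticity, the state of a body with reference configuration $\Omega\subset\RR^d$ is given by its deformation $y:\Omega\to\RR^d$, and stable states are found by minimizing a stored energy \cite{Ba77}. Two physical requirements make this problem hard to approximate. The energy density must blow up as $\det\nabla y\to0^+$, and different parts of the body must not overlap. The second requirement is usually expressed by the condition of Ciarlet and Ne\v{c}as \cite{CN},
\begin{equation}\label{CN}
 \int_\Omega\det\nabla y\,dx\leq |y(\Omega)|.
\end{equation}
Minimizers under \eqref{CN} exist in Sobolev spaces, but finite elements or smooth maps may fail to reach the minimal energy. This Lavrentiev phenomenon does occur in elasticity, even if all states of finite energy are continuous \cite{FHM,AKM}.

One way around it is to change the model by adding a term $\sigma\int_\Omega|D^2y|^s\,dx$, which for suitable exponents keeps $\det\nabla y$ away from zero \cite{HK}. In this setting, Mielke and Roub\'\i\v{c}ek \cite{MR} proved convergence of penalized finite element approximations. For $\sigma=0$, they obtain convergence in a scaling regime which is not explicitly known. Kr\"omer and Valdman \cite{KV} introduced a more tractable penalty for \eqref{CN}, the double integral \eqref{penalty} below. Their main result \cite[Theorem 4.6]{KV} is $\Gamma$-convergence without a scaling regime, for fixed $\sigma>0$, and they leave the limit $\sigma\to0$ open. The surface variant in \cite{KV2} also needs a fixed second-gradient term or a constraint enforcing local bi-Lipschitz bounds. For first-gradient energies, Kr\"omer and Reiter \cite{KR} recover \eqref{CN} from a singular self-repulsion term. In the plane, their result applies to the density $|F|^p+(\det F)^{-q}$ with $p>2$ and $q>p/(p-2)$. Their recovery sequences are as rough as the limit, so neither discretization nor regularization is covered.

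What is missing is the approximation of a homeomorphism by diffeomorphisms \emph{in energy}, the question behind the Ball-Evans problem \cite{Ba02}. Approximation in the norm of $W^{1,p}$ was achieved in the plane by Iwaniec, Kovalev and Onninen \cite{IKO} and by Hencl and Pratelli \cite{HP}, and it was recently announced in three dimensions \cite{OAI}. However, this norm does not control $(\det\nabla y)^{-q}$. Inverse maps are controlled in \cite{DP} for bi-Lipschitz maps and in \cite{Pr} in $W^{1,1}$; for an energy measuring area distortion, see \cite{Liu}. For
\begin{equation}\label{model}
 \int_\Omega\big(|\nabla y|^p+(\det\nabla y)^{-q}\big)\,dx,
\end{equation}
the planar question is the first part of Open problem 4 in Hencl's survey \cite{He}, and we know of no solution in the literature.

In this article, we solve it for all $p>1$ and $q>0$, on relatively compact subsets of arbitrary open sets (Theorem~\ref{thm:approx}) and on the whole of a Lipschitz domain (Corollary~\ref{cor:approx}), without prescribing boundary values. After describing the model in Section~\ref{sec:model}, we first show in Section~\ref{sec:pen} that the penalty of \cite{KV} detects violations of \eqref{CN} without any higher order bounds. Section~\ref{sec:approx} contains the approximation theorem. Together, they give our main result (Theorem~\ref{thm:main}): for $d=2$, the functionals of \cite{KV} converge to the constrained first-gradient energy whenever the mesh size, both penalty parameters and $\sigma$ tend to zero, at arbitrary rates. Here we assume that $q\geq p/(p-2)$, which cannot be improved (Proposition~\ref{prop:sharp}), and, unlike \cite{KV}, that the energy density is also bounded from above in terms of the integrand of \eqref{model}. The lower bound holds in every dimension, but recovery sequences for $d\geq3$ remain open.

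\section{The model and our assumptions}\label{sec:model}

\subsection{The elastic energy}
Except in Section~\ref{sec:approx}, $\Omega\subset\RR^d$ is a bounded Lipschitz domain, $p>d\geq2$, $q>0$ and $s>1$. Maps in $W^{1,p}$ are identified with their continuous representatives. Let $W:\Omega\times\RR^{d\times d}\to\RR\cup\{+\infty\}$ be a Carath\'eodory function which is polyconvex, i.e., $W(x,F)$ is a convex function of the minors of $F$. We assume that $W(x,F)$ is finite exactly if $\det F>0$, and that in this case
\begin{equation}\label{Wlower}
 W(x,F)\geq c_1\big(|F|^p+(\det F)^{-q}\big)-c_2 .
\end{equation}
Here and below, the $c_i$ are positive constants. The limit energy on $W^{1,p}(\Omega;\RR^d)$ is
\[
 E(y):=\begin{cases}\int_\Omega W(x,\nabla y)\,dx&\text{if \eqref{CN} holds},\\ +\infty&\text{otherwise}.\end{cases}
\]
For recovery sequences, and only where this is stated, we also require
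\begin{gather}
 W(x,F)\leq c_3\big(1+|F|^p+(\det F)^{-q}\big)\quad\text{if }\det F>0,\label{Wupper}\\
 d=2\quad\text{and}\quad q\geq\frac{p}{p-2}.\label{exponents}
\end{gather}

\subsection{Penalization, regularization and discretization}
The following terms are taken from \cite{KV}. For $\eps_1>0$, let $W_{\eps_1}$ be a real-valued Carath\'eodory function with
\begin{equation}\label{Weps}
\begin{aligned}
 &c_4\big(|F|^p+\max\{\eps_1,\det F\}^{-q}\big)-c_5\leq W_{\eps_1}(x,F)\leq W(x,F)+\eps_1,\\
 &W_{\eps_1}(x,F)\geq W(x,F)-\eps_1\quad\text{if }|F|\leq1/\eps_1\text{ and }\det F\geq\eps_1 .
\end{aligned}
\end{equation}
Fix $\beta>0$ and a continuous, strictly increasing $g:[0,\infty)\to[0,\infty)$ with $g(0)=0$. For $\eps_2>0$, put
\begin{equation}\label{penalty}
 E^{CN}_{\eps_2}(y):=\frac1{\eps_2^{\beta+d}}\int_\Omega\int_\Omega
 \Big[g(|\tilde x-x|)-g\Big(\frac{|y(\tilde x)-y(x)|}{\eps_2}\Big)\Big]^+d\tilde x\,dx .
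\end{equation}
For $\sigma>0$, let $E^{reg}_\sigma(y):=\sigma\int_\Omega|D^2y|^s\,dx$, with the value $+\infty$ if $D^2y\notin L^s$. For $h>0$, let $Y_h\subset W^{1,\infty}(\Omega;\RR^d)$ be finite dimensional subspaces containing the constants, such that for each $z\in C^\infty(\RR^d;\RR^d)$ there are $z_h\in Y_h$ with
\begin{equation}\label{FE}
 \lim_{h\to0}\|z_h-z\|_{W^{1,\infty}(\Omega)}=0,\qquad \limsup_{h\to0}\|D^2z_h\|_{L^s(\Omega)}<\infty .
\end{equation}
The second condition is dropped if only $\sigma=0$ is used. Piecewise affine elements are then admissible.

Each parameter may also be zero. We set $W_0:=W$, $E^{reg}_0:=0$ and $Y_0:=W^{1,p}(\Omega;\RR^d)$, and $E^{CN}_0(y)$ is $0$ if \eqref{CN} holds and $+\infty$ otherwise. With $\eps=(\eps_1,\eps_2)$, the approximating functionals are
\[
 E^h_{\eps,\sigma}(y):=\begin{cases}\int_\Omega W_{\eps_1}(x,\nabla y)\,dx+E^{CN}_{\eps_2}(y)+E^{reg}_\sigma(y)&\text{if }y\in Y_h,\\ +\infty&\text{otherwise}.\end{cases}
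\]

\begin{rem}
We do not need the conditions $s>d$ and $q>sd/(s-d)$ of \cite{KV}, nor polyconvexity of $W_{\eps_1}$. The energy density used for the computations in \cite{KV}, where $d=2$, $p=4$ and $q=6$, satisfies \eqref{Wupper} and \eqref{exponents}.
\end{rem}

\section{The penalty term without higher order bounds}\label{sec:pen}

The analysis of \eqref{penalty} in \cite{KV} rests on uniform local bi-Lipschitz bounds, which are lost as $\sigma\to0$. We use the degree instead. Recall that maps in $W^{1,p}$, $p>d$, are differentiable a.e., map null sets to null sets and satisfy the area formula (see \cite{HeKo}, e.g.). In particular, if $\det\nabla y>0$ a.e., then \eqref{CN} holds if and only if almost every point has at most one preimage.

\begin{thm}[overlap is detected]\label{thm:pen}
Let $y_k\rightharpoonup y$ in $W^{1,p}(\Omega;\RR^d)$ and $0<t_k\to0$. If $\det\nabla y>0$ a.e.\ and $y$ violates \eqref{CN}, then
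\[
 \liminf_{k\to\infty}\,t_k^\beta E^{CN}_{t_k}(y_k)>0 .
\]
\end{thm}

\begin{proof}
By the facts just recalled, there are points $x_1\neq x_2$ with $y(x_1)=y(x_2)=:z_0$ at which $y$ is differentiable with positive determinant. Let $r:=|x_1-x_2|/4$. For sufficiently small balls $B_i\Subset\Omega$ centered at $x_i$, of radius at most $r$, we have $z_0\notin y(\partial B_i)$ and $\deg(y,B_i,z_0)=1$. Choose a closed cube $Z$ centered at $z_0$ which misses $y(\partial B_1\cup\partial B_2)$. Since $y_k\to y$ uniformly, the stability of the degree gives $Z\subset y_k(B_1)\cap y_k(B_2)$ for large $k$.

Up to a null set, divide $Z$ into $n\leq Ct_k^{-d}$ congruent open cubes $Z_j$ of diameter at most $rt_k$, and let $A_{ij}:=B_i\cap y_k^{-1}(Z_j)$. These sets are pairwise disjoint. With $C_0:=\sup_k\|\nabla y_k\|_{L^p}^p$, at least $n/2$ indices $j$ therefore satisfy $\int_{A_{1j}\cup A_{2j}}|\nabla y_k|^p\,dx\leq2C_0/n$. For such $j$ and $i=1,2$,
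\[
 \frac{|Z|}{n}\leq\int_{A_{ij}}|\det\nabla y_k|\,dx\leq|A_{ij}|^{1-d/p}\Big(\frac{2C_0}{n}\Big)^{d/p},
\]
so that $|A_{ij}|\geq c/n$ with $c>0$ independent of $k$. On $A_{1j}\times A_{2j}$, the integrand of \eqref{penalty} is at least $g(2r)-g(r)>0$. Hence
\[
 t_k^\beta E^{CN}_{t_k}(y_k)\geq\frac{g(2r)-g(r)}{t_k^{d}}\cdot\frac n2\cdot\frac{c^2}{n^2}\geq\frac{c^2}{2C}\big(g(2r)-g(r)\big).\qedhere
\]
\end{proof}

The next fact is known, cf.\ \cite[Proposition 2.4]{KR}. We include the argument since we need the borderline case.

\begin{lem}\label{lem:inj}
Let $d=2$ and let $y\in W^{1,p}(\Omega;\RR^2)$ satisfy \eqref{CN}, $\det\nabla y>0$ a.e.\ and $|\nabla y|^2/\det\nabla y\in L^1(\Omega)$. Then $y$ is injective in $\Omega$.
\end{lem}

\begin{proof}
By a theorem of Iwaniec and \v{S}ver\'ak \cite{IS}, a nonconstant $W^{1,2}$-map of a planar domain with nonnegative determinant and integrable distortion is open. If $y(x_1)=y(x_2)$ with $x_1\neq x_2$, the images of disjoint neighborhoods of $x_1$ and $x_2$ thus overlap in a nonempty open set. This contradicts \eqref{CN}.
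\end{proof}

\section{Approximation of planar homeomorphisms in energy}\label{sec:approx}

In this section, $1<p<\infty$, and $\psi:(0,\infty)\to[0,\infty)$ is convex and nonincreasing with
\begin{equation}\label{doubling}
 \psi(t/2)\leq C\big(1+\psi(t)\big)\quad\text{for all }t>0 .
\end{equation}
Examples are $\psi(t)=t^{-q}$ for any $q>0$ and $\psi(t)=[-\log t]^+$. A \emph{diffeomorphism near $\overline U$} is an injective $C^\infty$-map from a neighborhood of $\overline U$ to $\RR^2$ with everywhere positive Jacobian determinant.

\begin{thm}[approximation in energy]\label{thm:approx}
Let $\Omega\subset\RR^2$ be open, and let $y\in W^{1,p}_{loc}(\Omega;\RR^2)$ be continuous and injective with $J:=\det\nabla y>0$ a.e.\ and $\psi(J)\in L^1_{loc}(\Omega)$. Then for every open $U\Subset\Omega$, there are diffeomorphisms $f_k$ near $\overline U$ such that
\[
 \|f_k-y\|_{L^\infty(U)}+\|\nabla f_k-\nabla y\|_{L^p(U)}+\|\psi(\det\nabla f_k)-\psi(J)\|_{L^1(U)}\to0 .
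\]
\end{thm}

\begin{rem}[idea of the proof and its sources]
We tile the deformed configuration by bricks of size $\delta$ and triangulate $\Omega$ so finely that the image of each triangle is much smaller than a brick. The preimage of a brick is replaced by a polygon which may contain arbitrarily many triangles. We map it onto the brick so that each triangle keeps, up to a factor, at least the area it had under $y$. Each triangle may be stretched to a length of order $\delta$, and this freedom makes the problem combinatorial.

Preimages of a grid in the target are used in \cite{IKO}, and the separate treatment of cells where $y$ is almost affine follows \cite{DP,HP}. The maximal function enters as in Lipschitz truncation. Lemmas~\ref{lem:outer} and~\ref{lem:ext} borrow from graph drawing, namely from cartograms \cite{Alam} and from drawings by nested arcs on both sides of a path through all vertices \cite{KW}. Our additional task is to obtain pointwise bounds for a map with prescribed boundary values.
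\end{rem}

\subsection{Extensions with a lower bound for the determinant}
A \emph{polygon} is the closed region bounded by a simple closed polygonal curve. All triangulations are conforming, $|e|$ is the length of an edge $e$, and $\varphi'$ is the derivative of $\varphi$ with respect to arc length. For $\Lambda\geq1$, we call $(P,\cT,w,R,\varphi)$ \emph{$\Lambda$-admissible} if the following holds.
\begin{enumerate}
\item[(A1)] $\cT$ is a finite triangulation of the polygon $P$ with all angles at least $1/\Lambda$, and the weights $w_T>0$, $T\in\cT$, satisfy $\sum_Tw_T\leq\Lambda$.
\item[(A2)] $R\subset\RR^2$ is compact and convex, $\diam R\leq\Lambda$, and $R$ contains a disk of radius $1/\Lambda$.
\item[(A3)] $\varphi:\partial P\to\partial R$ is a Lipschitz homeomorphism. If $e\subset\partial P$ is an edge of $T\in\cT$, then $w_T/\Lambda\leq|e||\varphi'|\leq\Lambda$ a.e.\ on $e$.
\item[(A4)] There is an edge $e_0\subset\partial P$ such that $|e_0||\varphi'|\geq1/\Lambda$ a.e.\ on $e_0$ and $\varphi(\partial P\setminus e_0)$ has length at least $1/\Lambda$.
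\end{enumerate}
A set as in (A2) is bi-Lipschitz equivalent to the unit disk by a radial map, with a constant depending only on $\Lambda$. Consequently, an $L$-bi-Lipschitz map between the boundaries of two such sets has a radial extension which is $C(L,\Lambda)$-bi-Lipschitz. We will use this to normalize $R$ and $\varphi$.

\begin{lem}\label{lem:outer}
Let $(P,\cT,w,R,\varphi)$ be $\Lambda$-admissible, and suppose that all vertices of $\cT$ lie on $\partial P$. Then $\varphi$ extends to a bi-Lipschitz homeomorphism $f:P\to R$ such that
\begin{equation}\label{ext}
 |\nabla f|\leq\frac{C}{\diam T}\quad\text{and}\quad|\det\nabla f|\geq\frac{w_T}{C|T|}\quad\text{a.e.\ in each }T\in\cT,
\end{equation}
where $C$ depends only on $\Lambda$.
\end{lem}

\begin{proof}
By (A3), (A4) and the preceding observation, we may assume that $R=[0,1]\times[0,2]$ and that $\varphi$ maps $e_0$ with constant speed onto the union of the left, top and right sides. Each vertex $A$ then has an image $\varphi(A)=(\alpha_A,0)$. We always write edges as $e=[A,B]$ with $\alpha_A<\alpha_B$. Put
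\[
 w_e:=\frac{\sum_{T\supset e}w_T}{6\sum_Tw_T},\quad\text{so that}\quad\sum_ew_e=\frac12\quad\text{and}\quad w_e\geq\frac{w_T}{6\Lambda}\ \text{ if }e\subset T .
\]

{\bf (i) Subdividing $P$.}
The edges of $\cT$ form a binary tree with root $e_0$, whose leaves are the other boundary edges. Indeed, if $e=[A,B]$ is not a leaf, let $T_e$ be the triangle containing $e$ on the side away from $e_0$ (for $e=e_0$, the only triangle containing $e$). Its third vertex $A'$ satisfies $\alpha_A<\alpha_{A'}<\alpha_B$, and $[A,A']$ and $[A',B]$ are the left and the right child of $e$.

We assign two points $b_e,b_e^*$ to each edge. Let $b_{e_0}$ be the midpoint of $e_0$. If $e$ is not a leaf, $b_e^*$ is the incenter of $T_e$, and $b_{\tilde e}:=b_e^*$ for both children $\tilde e$. If $e=[A,B]$ is a leaf, $b_e^*$ is the barycenter of the triangle $ABb_e$. Then $P$ is triangulated by
\begin{equation}\label{subtri}
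 Ab_eb_e^*\ \text{ and }\ Bb_eb_e^*\quad(e=[A,B]\text{ any edge}),\qquad ABb_e^*\quad(e\text{ a leaf}).
\end{equation}
To see this for an interior edge, note that the angles of the quadrilateral $Ab_eBb_e^*$ at $A$ and $B$ are averages of two angles of $\cT$, so that it is strictly convex. This also shows that the triangles \eqref{subtri} have angles bounded below in terms of $\Lambda$ and diameters comparable to $|e|$. Each of them lies in the union of the triangles $T\supset e$.

{\bf (ii) Nested arches in $R$.}
To each edge $e$ we assign an interval $[l_e,r_e]$, a point $\xi_e\in[l_e,r_e]$ and a height $H_e$. The length $r_e-l_e$ will be twice the total weight of $e$ and all its descendants. For the root, we take $[0,1]$, $\xi_{e_0}:=\frac12$ and $H_{e_0}:=2$. If $e$ is not a leaf, a unique point $\xi_e^*$ divides $[l_e+w_e,r_e-w_e]$ into a left and a right interval of the lengths required for the left and the right child. Both children receive the point $\xi_e^*$ and the height $H_e^*:=H_e-w_e$. If $e$ is a leaf, we put $\xi_e^*:=l_e+w_e=r_e-w_e$ and $H_e^*:=1$. Since the weights sum to $\frac12$, we always have $H_e^*\geq1$ and $H_e-H_e^*\geq w_e$.

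Fix $e=[A,B]$, and let $(b,l,r,\xi,H)$ be the affine function of $\tau\in[0,1]$ with the values
\[
 (b_e,l_e,r_e,\xi_e,H_e)\ \text{ at }\tau=0,\qquad(b_e^*,l_e+w_e,r_e-w_e,\xi_e^*,H_e^*)\ \text{ at }\tau=1 .
\]
Then $l\leq\xi\leq r$. The \emph{arch} $\Gamma_e(\tau)$ is the polygonal path through
\[
 (\alpha_A,0),\quad(l,1),\quad(l,H),\quad(\xi,H),\quad(r,H),\quad(r,1),\quad(\alpha_B,0).
\]
Let $f$ map the segments $[A,b(\tau)]$ and $[B,b(\tau)]$, each with constant speed, onto the parts of $\Gamma_e(\tau)$ leading from $(\alpha_A,0)$ and $(\alpha_B,0)$, respectively, to $(\xi,H)$. For a leaf $e$, we define $f$ on the remaining triangle $ABb_e^*$ by
\begin{equation}\label{cone}
 f\big((1-t)b_e^*+t\zeta\big):=(1-t)(\xi_e^*,1)+t\varphi(\zeta),\qquad\zeta\in e,\ t\in[0,1].
\end{equation}
These definitions agree on common sides of the triangles \eqref{subtri}, and $f=\varphi$ on $\partial P$.

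As $l$ strictly increases while $r$ and $H$ strictly decrease, the arches of $e$ are disjoint except for their endpoints, and they fill the region between $\Gamma_e(0)$ and $\Gamma_e(1)$. If $e$ is a leaf, the region under $\Gamma_e(1)$ is the triangle covered by \eqref{cone}. Otherwise, the path through $(\alpha_{A'},0)$, $(\xi_e^*,1)$, $(\xi_e^*,H_e^*)$ divides it into the regions under the initial arches of the two children. By induction starting from the leaves, $f$ is a homeomorphism of $P$ onto the region under $\Gamma_{e_0}(0)$, which is $R$.

{\bf (iii) Estimates.}
For \eqref{cone}, $|\det\nabla f|$ equals $|\varphi'(\zeta)|$ divided by the height of $b_e^*$ over $e$, and both bounds in \eqref{ext} follow from (A3). By symmetry, it remains to treat $\Delta:=Ab_eb_e^*$. Write $x=A+t(b(\tau)-A)$ with $t,\tau\in[0,1]$, and let
\[
 \ell(\tau):=|(l-\alpha_A,1)|,\qquad L(\tau):=\ell+(H-1)+(\xi-l).
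\]
Then $1\leq\ell\leq L\leq4$, and the derivatives of $l,H,\ell,L$ are bounded by an absolute constant. On the three segments of the half-arch,
\[
 f=\begin{cases}(\alpha_A,0)+\frac{tL}{\ell}\,(l-\alpha_A,1)&\text{if }tL\leq\ell,\\
 (l,\,1+tL-\ell)&\text{if }\ell\leq tL\leq\ell+H-1,\\
 (l+tL-\ell-H+1,\,H)&\text{if }\ell+H-1\leq tL .\end{cases}
\]
In the last two cases, $t\geq\frac14$. Thus $|\partial_tf|\leq4$ and $|\partial_\tau f|\leq Ct$ throughout. Moreover, $|\det(\partial_tf,\partial_\tau f)|$ equals $t(L/\ell)^2w_e$, $Lw_e$ and $L(H_e-H_e^*)$, respectively, and so it is always at least $tw_e$. Since
\[
 \nabla f\,(b(\tau)-A)=\partial_tf,\qquad\nabla f\,(b_e^*-b_e)=t^{-1}\partial_\tau f,
\]
we get $|\nabla f|\leq C/\diam\Delta$ and $|\det\nabla f|\geq w_e/(2|\Delta|)$. This proves \eqref{ext}.

Finally, a Lipschitz homeomorphism with $|\det\nabla f|$ bounded away from zero is quasiconformal up to a reflection. Its inverse is therefore a Sobolev map with bounded gradient, and thus Lipschitz on the convex set $R$.
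\end{proof}

\begin{lem}\label{lem:ext}
Let $(P,\cT,w,R,\varphi)$ be $\Lambda$-admissible, where $\cT$ consists of isosceles right triangles and may have interior vertices. Then the conclusion of Lemma~\ref{lem:outer} holds.
\end{lem}

\begin{proof}
We cut $P$ into two polygons to which Lemma~\ref{lem:outer} applies. If $A$ is a vertex of $T\in\cT$, let $A_T$ be the midpoint between $A$ and the incenter of $T$. Then $P$ is tiled by the following pieces:
\begin{enumerate}
\item[(a)] for each $T$, the triangle spanned by its three points $A_T$;
\item[(b)] for each interior edge $[A,B]=T\cap\tilde T$, the parallelogram $A_TB_TB_{\tilde T}A_{\tilde T}$;
\item[(c)] for the same edges, the triangles $AA_TA_{\tilde T}$ and $BB_TB_{\tilde T}$;
\item[(d)] for each boundary edge $[A,B]\subset T$, the trapezoid $ABB_TA_T$.
\end{enumerate}
Here we use again that $A$, $B$ and the incenters of $T$, $\tilde T$ span a convex quadrilateral; the piece (b) joins the midpoints of its sides. For each interior vertex $A$, merge the triangles (c) around $A$ into one polygon, which is star-shaped and has only points $A_T$ as vertices. Triangulate these polygons and the pieces (b) and (d) by diagonals. We obtain a triangulation $\cT'$ of $P$ with the same boundary edges as $\cT$, whose interior vertices are exactly the points $A_T$.

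Each piece is determined by the triangles of $\cT$ around one vertex, and up to similarity there are only finitely many such configurations. Hence, with absolute constants, the angles of $\cT'$ are bounded below, overlapping triangles of $\cT$ and $\cT'$ have comparable diameters, and each $T\in\cT$ overlaps boundedly many $T'\in\cT'$. (Overlapping means that the interiors intersect.) Let $w'_{T'}$ be the sum of the $w_T$ over all $T$ overlapping $T'$. Then $\sum w'_{T'}\leq C\Lambda$. A triangle $T'$ containing a boundary edge lies in the triangle $T$ containing this edge, so (A3) also holds for $\cT'$ and $w'$.

Choose a spanning tree of the dual graph of $\cT$. Let $P_1$ be the union of all pieces (a), the pieces (b) which correspond to edges of the tree, and the piece (d) of $e_0$. These convex pieces are glued along sides in the pattern of a tree. Two of them without a common side can only meet at a point $A_T$, where both are adjacent to the piece (a) of $T$. Every $A_T$ also belongs to a piece (c) or (d) which was not selected. Thus $P_1$ is a polygon, all points $A_T$ lie on $\partial P_1$, and $P_1\cap\partial P=e_0$. The closure $\Sigma$ of $\partial P_1\setminus e_0$ is a simple arc which divides $P$ into $P_1$ and a second polygon $P_2$. Neither has a vertex of $\cT'$ in its interior.

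We may assume that $R$ is the unit disk. By (A4), the chord joining the endpoints of $\varphi(e_0)$ divides $R$ into two sets $R_1\supset\varphi(e_0)$ and $R_2$ which satisfy (A2) with a constant $C(\Lambda)$. Pick an edge $e_1\subset\Sigma$. Extend $\varphi$ by a homeomorphism of $\Sigma$ onto the chord, affine on each edge $e$, with $|\varphi(e)|$ proportional to
\[
 \sum_{T'\supset e}w'_{T'}\quad\text{if }e\neq e_1,\qquad1+\sum_{T'\supset e}w'_{T'}\quad\text{if }e=e_1 .
\]
The sum of these numbers lies between $1$ and $C(\Lambda)$. Therefore, the data on $P_i$ with target $R_i$ and distinguished edge $e_1$ are $C(\Lambda)$-admissible for $i=1,2$. The two maps given by Lemma~\ref{lem:outer} combine to the required extension.
\end{proof}

\subsection{Construction of the approximations}
For the final smoothing, we use the following part of \cite[Theorem 1.1]{DP}.

\begin{thm}[Daneri and Pratelli]\label{thm:DP}
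Let $V\subset\RR^2$ be open and bounded, and let $f:V\to f(V)\subset\RR^2$ be an orientation preserving $L$-bi-Lipschitz map. Then $f$ is the limit, uniformly and in $W^{1,p}(V)$, of smooth orientation preserving diffeomorphisms $V\to f(V)$ which are $CL^{28/3}$-bi-Lipschitz, with an absolute constant $C$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
It suffices to find, for every $U\Subset\Omega$, approximations which are orientation preserving and bi-Lipschitz on $\overline U$. Indeed, we can then do so on a set $V$ with $U\Subset V\Subset\Omega$ and apply Theorem~\ref{thm:DP} to each of these maps. The determinants of its smooth approximations stay in a compact subset of $(0,\infty)$, so the term involving $\psi$ converges, too.

{\bf (i) Preparations.}
After shrinking $\Omega$, we may assume that it is bounded and that $|\nabla y|^p+\psi(J)\in L^1(\Omega)$. The set $y(\Omega)$ is open and $v:=y^{-1}$ is continuous. By the Gehring-Lehto theorem, planar Sobolev homeomorphisms are differentiable a.e.\ (see \cite{HeKo}). Hence $y$ preserves orientation, and by the area formula,
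\begin{equation}\label{area}
 \int_XJ\,dx\leq|y(X)|\quad\text{for all Borel sets }X\subset\Omega .
\end{equation}
Let $M$ be the Hardy-Littlewood maximal function of $|\nabla y|$, extended by zero. As $p>1$,
\[
 \Theta:=1+M^p+\psi(J)\in L^1(\Omega).
\]
By the theorems of Lusin and Egorov, there are compact sets $K\subset\overline U$, with $\int_{\overline U\setminus K}\Theta\,dx$ arbitrarily small, such that $\nabla y|_K$ is continuous with positive determinant and
\[
 y(x')=y(x)+\nabla y(x)(x'-x)+o(|x'-x|)\quad\text{as }x'\to x,\ x'\in\Omega,
\]
uniformly in $x\in K$. Fix such a set. Since $v$ is uniformly continuous near $K':=y(K)$, it is uniformly differentiable at the points of $K'$ in the same sense.

Let $\eta$ and $\delta$ be negative integer powers of $2$, with $\eta$ small depending on $K$, and $\delta$ small depending on $K$ and $\eta$. Put $\kappa:=\delta/100$. Constants $C$ depend only on $p$ and $\psi$. Constants $C_K$ and $C_{K,\eta}$ may also depend on $y$ and on their subscripts, but never on $\delta$. We write $N_r(X)$ for the closed $r$-neighborhood of $X$. For small $\delta$,
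\[
 U_\delta:=v\big(N_{40\delta}(y(\overline U))\big)\quad\text{and}\quad K_\delta:=v\big(N_{40\delta}(K')\big)
\]
are well defined compact subsets of $\Omega$. They decrease to $\overline U$ and $K$ as $\delta\to0$.

{\bf (ii) A mesh adapted to $y$.}
For $x\in\Omega$, let
\[
 \rho(x):=\max\{r>0\mid B_r(x)\subset\Omega,\ \diam y(B_r(x))\leq\kappa\}.
\]
This function is positive and $1$-Lipschitz. The maximal closed dyadic squares $Q\subset\Omega$ with $4\diam Q\leq\min_Q\rho$ form a locally finite tiling of $\Omega$. Maximality gives $\rho<10\diam Q$ on $Q$, so the side lengths of touching squares differ at most by a factor $2$. Join the center of each square to all corners of squares of the tiling which lie on its boundary. This yields a conforming triangulation of $\Omega$ by isosceles right triangles, the \emph{mesh}. Its triangles satisfy
\[
 4\diam T\leq\rho\leq20\diam T\ \text{ on }T,\qquad\diam y(T)\leq\kappa .
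\]

Since $y$ is injective, $\sup_{U_\delta}\rho\to0$ as $\delta\to0$. In particular, $B_{2\rho(x)}(x)\subset\Omega$ for $x\in U_\delta$. As $y$ is a homeomorphism, for a.e.\ $t\in(\rho(x),2\rho(x))$ we have
\[
 \kappa\leq\diam y(B_t(x))=\diam y(\partial B_t(x))\leq\int_{\partial B_t(x)}|\nabla y|\,d\mathcal H^1 .
\]
Integration in $t$ gives $\kappa\rho(x)\leq4\pi\rho(x)^2M(x)$, and thus
\begin{equation}\label{maximal}
 \frac{\delta}{\diam T}\leq CM(x)\quad\text{for }x\in T\cap U_\delta .
\end{equation}

Each point of $K_\delta$ lies within $C_K\delta$ of a point of $K$, and on that scale $y$ differs from an affine map by $o(\delta)$. Hence $\rho\geq\delta/C_K$ on $K_\delta$. For small $\eta$, this implies that
\begin{equation}\label{lattice}
\begin{gathered}
 \rho>2\eta\delta\text{ on }K_\delta\text{, and all mesh triangles meeting }K_\delta\\
 \text{have their vertices in }\eta\delta\ZZ^2 .
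\end{gathered}
\end{equation}

{\bf (iii) Pulling back a brick wall.}
The \emph{bricks} are the rectangles $\delta([i,i+2]\times[j,j+1])$ with $i,j\in\ZZ$ and $i+j$ even. The points of $\delta\ZZ^2$, called \emph{nodes}, divide the boundary of each brick into six \emph{links} of length $\delta$. Every node belongs to exactly one vertical link, and two different bricks are either disjoint or share exactly one link. Let $\cB$ be the set of bricks meeting $N_{5\delta}(y(\overline U))$, and let $\cW$ be the union of the boundaries of all bricks meeting $N_{10\delta}(y(\overline U))$. Then $\cW$ contains every link that touches a brick of $\cB$. The maximal horizontal segments in $\cW$ are called \emph{rows}.

A node $z\in\cW$ is \emph{near} if $\dist(z,K')\leq10\delta$. In this case, let $a_z$ be a point of $\eta\delta\ZZ^2$ closest to $v(z)$. Otherwise, let $a_z$ be a vertex of a mesh triangle containing $v(z)$. We now define a continuous, piecewise affine map $\gamma:\cW\to\Omega$ with $\gamma(z)=a_z$ at the nodes and
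\begin{equation}\label{track}
 |y(\gamma(\zeta))-\zeta|\leq2\kappa\quad\text{for }\zeta\in\cW .
\end{equation}
If both ends of a link $e=[z,z']$ are near, $\gamma$ is affine on $e$. Then $|\gamma-v|\leq\eta\delta+o(\delta)<\rho\circ v$ on $e$, which gives \eqref{track}.

For any other link, choose successive points $z=\zeta_0,\dots,\zeta_n=z'$ on $e$ with steps at most $\kappa$, and mesh triangles $T_i\ni v(\zeta_i)$. If an endpoint is not near, we use the triangle chosen for it above. Only finitely many triangles meet $v(e)$, and so for sufficiently small steps, $T_{i-1}$ and $T_i$ intersect and share a vertex $x_i$. Let $x_0:=a_z$ and $x_{n+1}:=a_{z'}$, and let $\gamma$ run through $[x_i,x_{i+1}]$ on the part of $e$ closest to $\zeta_i$. This segment lies in the disk of radius $\rho(v(\zeta_i))$ around $v(\zeta_i)$, whence \eqref{track}. It is a mesh edge or a point, unless it is the first or last segment and the corresponding node is near.

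{\bf (iv) Removing self-intersections.}
The segments used by $\gamma$, subdivided at all their endpoints and crossings, form a finite plane graph $\cG$. On a row $L$, the map $\gamma$ is a walk in $\cG$. Erase its loops, making the map constant on the corresponding parameter intervals. This gives a monotone parametrization $\gamma_L$ of a simple arc $\Gamma_L$. By \eqref{track}, the erased intervals have length at most $4\kappa$, and $\gamma_L$ still satisfies \eqref{track} because it does so at both ends of each such interval. Arcs of different rows are therefore disjoint.

Let $e=[z,z']$ be a vertical link joining the rows $L\ni z$ and $L'\ni z'$. If $z$ lies in an erased interval, prolong $\gamma(e)$ along the erased loop from $a_z$ to $\gamma_L(z)$, and do the same at $z'$. The resulting path joins $\Gamma_L$ to $\Gamma_{L'}$, and its image under $y$ lies in $N_{6\kappa}(e)$. It contains a simple path $\Gamma_e$ in $\cG$ which meets $\Gamma_L\cup\Gamma_{L'}$ exactly in its endpoints $\hat a_z\in\Gamma_L$ and $\hat a_{z'}\in\Gamma_{L'}$. All other rows and vertical links have distance at least $\delta$ from $e$, so their arcs miss $\Gamma_e$.

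If $\hat a_z=\gamma_L(\zeta)$, then $|\zeta-z|=\dist(\zeta,e)\leq8\kappa$. Hence the points $\hat a_z$ are distinct and appear on $\Gamma_L$ in the order of the nodes. For a horizontal link $e=[z,z']$ of a brick in $\cB$, let $\Gamma_e$ be the part of $\Gamma_L$ between $\hat a_z$ and $\hat a_{z'}$. For all links of bricks in $\cB$, we now have simple arcs which meet only at the endpoints corresponding to common nodes, and
\begin{equation}\label{arcs}
 y(\Gamma_e)\subset N_{\delta/10}(e),\qquad|y(\hat a_z)-z|\leq\delta/10 .
\end{equation}

For $R\in\cB$, the six arcs form a Jordan curve $\Gamma_R$. By \eqref{arcs}, $y(\Gamma_R)$ is homotopic to $\partial R$ within $N_{\delta/10}(\partial R)$. Comparing winding numbers, we see that it has the orientation of $\partial R$, and that the region it bounds contains the center of $R$ and lies in $N_{\delta/10}(R)\subset y(\Omega)$. Applying $v$, we find that the polygon $D_R$ bounded by $\Gamma_R$ lies in $\Omega$, and
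\begin{equation}\label{cells}
 \text{center of }R\ \in\ y(\operatorname{int}D_R),\qquad y(D_R)\subset N_{\delta/10}(R).
\end{equation}
For $R'\neq R$, the set $\Gamma_{R'}\setminus\Gamma_R$ is connected. It contains a point $\hat a_z$ with $z\notin R$, which is outside $D_R$ by \eqref{arcs} and \eqref{cells}. Thus all of it is outside $D_R$. The connected set $\operatorname{int}D_R$ therefore misses $\Gamma_{R'}$, and by \eqref{cells} it is not contained in $D_{R'}$. Hence it misses $D_{R'}$, and by symmetry,
\begin{equation}\label{disjoint}
 D_R\cap D_{R'}=\Gamma_R\cap\Gamma_{R'}.
\end{equation}

{\bf (v) Three types of bricks.}
We say that $R\in\cB$ is of type I if it meets $K'$, of type II if $0<\dist(R,K')\leq20\delta$, and of type III otherwise. By \eqref{track} and \eqref{arcs}, only links within distance $\delta$ of $R$ contribute segments that meet $\Gamma_R$.

\emph{Type I.} Let $z_0\in R\cap K'$, and let $\hat R$ be the rectangle $R$ enlarged by $2\delta$ on each side. Its nodes belong to $\cW$ and are near. Cut each lattice square in $\hat R$ along a diagonal, and let $v_R$ be the piecewise affine interpolation of the values $a_z$. Uniform differentiability gives
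\begin{equation}\label{typeI}
 |\nabla v_R-\nabla v(z_0)|\leq C\eta\quad\text{a.e.\ in }\hat R
\end{equation}
for small $\delta$. Thus $v_R$ is $C_K$-bi-Lipschitz on the convex set $\hat R$. Since $\gamma=v_R$ is injective on $\cW\cap\hat R$, no erased interval comes within distance $\delta$ of $R$, and $\hat a_z=a_z$ for the nodes of $R$. Consequently, $\Gamma_e=v_R(e)$ for all links of $R$, and $D_R=v_R(R)$.

\emph{Type II.} By \eqref{lattice}, all segments of $\gamma$ meeting $\Gamma_R$ have their endpoints in $\eta\delta\ZZ^2$, and they lie in a disk of radius $C_K\delta$. Up to translation, the polygon $\delta^{-1}D_R$ with its six marked points $\delta^{-1}\hat a_z$ thus belongs to a finite family which does not depend on $\delta$.

\emph{Type III.} No near node is involved. Hence each $\Gamma_e$, $e\subset\partial R$, is a union of mesh edges, and $D_R$ is triangulated by mesh triangles.

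{\bf (vi) Definition of the approximation $f$.}
For a mesh triangle $T$ and a mesh edge $S$, let
\[
 w_T:=\delta^{-2}\int_TJ\,dx,\qquad w_S:=\sum_{T\supset S}w_T .
\]
We first define homeomorphisms $f:\Gamma_e\to e$ with $f(\hat a_z)=z$. If $e$ does not belong to a brick of type III, $f$ has constant speed. Otherwise, $\Gamma_e$ consists of mesh edges $S_1,\dots,S_n$, and $f$ is affine on each of them with
\begin{equation}\label{lengths}
 |f(S_i)|=\frac\delta3\bigg(\frac{|S_i|}{\sum_j|S_j|}+\frac{w_{S_i}}{\sum_jw_{S_j}}+\mathbf 1_{\{i=1\}}\bigg).
\end{equation}
By \eqref{area} and \eqref{arcs}, $\sum_jw_{S_j}\leq3\delta^{-2}|N_{11\kappa}(e)|\leq C$.

Next, we extend $f$ to bi-Lipschitz maps $D_R\to R$. For type I, let $f:=v_R^{-1}$. This matches the boundary values, because bricks of types I and III never touch.

For type II, the speed of $f$ on $\Gamma_R$ lies between $1/C_{K,\eta}$ and $C_{K,\eta}$. In the case \eqref{lengths}, the lower bound comes from the first summand and the upper bound from $|S_i|\geq\eta\delta$. Each of the finitely many polygons in step (v) is the image of a rectangle under a piecewise affine homeomorphism. Combining this with a radial extension, we obtain a $C_{K,\eta}$-bi-Lipschitz extension $f:D_R\to R$.

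For type III, \eqref{area} and \eqref{cells} give $\sum_{T\subset D_R}w_T\leq C$. Thus $D_R$ with the mesh, the weights $w_T$, the target $\delta^{-1}R$ and the boundary map $\delta^{-1}f$ is $\Lambda$-admissible with an absolute constant $\Lambda$. Here, the second summand in \eqref{lengths} yields the lower bound in (A3), and the third one yields (A4). Lemma~\ref{lem:ext} and \eqref{maximal} provide an extension with
\begin{equation}\label{typeIII}
 |\nabla f|\leq CM,\qquad|\det\nabla f|\geq\frac1{C|T|}\int_TJ\,dx\qquad\text{a.e.\ in each }T\subset D_R .
\end{equation}

By \eqref{disjoint}, $f$ is a homeomorphism of $D:=\bigcup_{R\in\cB}D_R$ onto $\bigcup_{R\in\cB}R$. It preserves orientation since it does so on each $\Gamma_R$. By \eqref{cells},
\begin{equation}\label{uniform}
 |f-y|\leq3\delta\quad\text{on }D .
\end{equation}
The map $y\circ f^{-1}$ is thus defined on $N_{5\delta}(y(\overline U))$ and moves points by at most $3\delta$. By Brouwer's theorem, its image contains $N_\delta(y(\overline U))$. Hence $\overline U\subset\operatorname{int}D$. As $f$ is injective and locally bi-Lipschitz in $\operatorname{int}D$, it is bi-Lipschitz on $\overline U$.

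{\bf (vii) The energy of $f$.}
Let $\Phi(F):=1+|F|^p+\psi(\det F)$, and let $D^{I}$, $D^{II}$, $D^{III}$ be the unions of the polygons $D_R$ of the three types. We have $D^{III}\subset U_\delta\setminus K$. From \eqref{typeIII}, the monotonicity of $\psi$, \eqref{doubling} and Jensen's inequality on each triangle, we get
\[
 \int_{D^{III}}\Phi(\nabla f)\,dx\leq C\int_{U_\delta\setminus K}\Theta\,dx ,
\]
where $C$ is independent of $K$ and $\eta$. On $D^I\cup D^{II}$, we have $\Phi(\nabla f)\leq C_{K,\eta}$, and as $\delta\to0$,
\[
 |D^{II}|\leq C_{K,\eta}\,|N_{23\delta}(K')\setminus K'|\to0,\qquad|D^I\setminus K|\leq|K_\delta\setminus K|\to0 .
\]
Finally, \eqref{typeI} and the continuity of $\nabla y|_K$ give $|\nabla f-\nabla y|\leq C_K\eta$ a.e.\ on $D^I\cap K$ for small $\delta$. Since $\psi$ is locally Lipschitz and $\Phi(\nabla y)\leq\Theta$ a.e., we conclude that
\begin{multline*}
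 \limsup_{\delta\to0}\int_U\big(|\nabla f-\nabla y|^p+|\psi(\det\nabla f)-\psi(J)|\big)\,dx\\
 \leq C\int_{\overline U\setminus K}\Theta\,dx+C_K\eta .
\end{multline*}
The right hand side becomes arbitrarily small if we choose first $K$ and then $\eta$. Together with \eqref{uniform}, this completes the proof.
\end{proof}

To reach the boundary, we shrink the domain as in \cite{KV,KR}.

\begin{cor}\label{cor:approx}
In the situation of Theorem~\ref{thm:approx}, suppose that $\Omega$ is a bounded Lipschitz domain, $y\in W^{1,p}(\Omega;\RR^2)$ and $\psi(J)\in L^1(\Omega)$. Then there are diffeomorphisms $f_k$ near $\overline\Omega$ with $f_k\to y$ in $W^{1,p}(\Omega;\RR^2)$ and $\psi(\det\nabla f_k)\to\psi(J)$ in $L^1(\Omega)$.
\end{cor}

\begin{proof}
Gluing the inward directions of Lipschitz charts by a partition of unity, we obtain $X\in C_c^\infty(\RR^2;\RR^2)$ such that for large $j$, $\Psi_j:=\mathrm{id}+X/j$ is a diffeomorphism of $\RR^2$ with $\Psi_j(\overline\Omega)\subset\Omega$, cf.\ \cite[Lemma 2.6]{KR}. By the density of continuous functions, $u\circ\Psi_j\to u$ in $L^r(\Omega)$ for all $u\in L^r(\Omega)$ and $1\leq r<\infty$. Hence $y_j:=y\circ\Psi_j\to y$ in $W^{1,p}(\Omega;\RR^2)$. By \eqref{doubling}, the functions $\psi(\det\nabla y_j)\leq C(1+\psi(J)\circ\Psi_j)$ are equi-integrable, and so they converge to $\psi(J)$ in $L^1(\Omega)$. Now apply Theorem~\ref{thm:approx} to $y_j$ on $\Psi_j^{-1}(\Omega)$ with $U=\Omega$, and take a diagonal sequence.
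\end{proof}

\section{Convergence of the energies}\label{sec:conv}

We return to the setting of Section~\ref{sec:model} and state our main result.

\begin{thm}\label{thm:main}
Let $(h(k),\eps_1(k),\eps_2(k),\sigma(k))\in[0,\infty)^4$ be any sequence converging to zero, and write $E_k:=E^{h(k)}_{\eps(k),\sigma(k)}$. Then the following holds for every $y\in W^{1,p}(\Omega;\RR^d)$.
\begin{enumerate}
\item[(i)] If $y_k\rightharpoonup y$ weakly in $W^{1,p}$, then $\liminf_kE_k(y_k)\geq E(y)$.
\item[(ii)] If \eqref{Wupper} and \eqref{exponents} hold, then there are $y_k\in Y_{h(k)}$ with $y_k\to y$ strongly in $W^{1,p}$ and $E_k(y_k)\to E(y)$. If $E(y)<\infty$, they can be chosen such that for large $k$, $y_k$ is bi-Lipschitz on $\overline\Omega$ and $E^{CN}_{\eps_2(k)}(y_k)=0$.
\end{enumerate}
\end{thm}

\begin{rem}[special cases]
Under \eqref{Wupper} and \eqref{exponents}, $E_k$ thus $\Gamma$-converges to $E$ with respect to both weak and strong convergence in $W^{1,p}$. For $h=\eps_1=\eps_2=0$, this identifies the limit as $\sigma\to0$ of the second-gradient energies obtained in \cite{KV}. For $\sigma=0$, it gives convergence of piecewise affine elements with the penalty \eqref{penalty}, for every $\beta>0$, with or without truncation of the determinant term.
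\end{rem}

\begin{rem}[limitations]
As in \cite[Theorem 4.6]{KV}, all integrals are evaluated exactly and no Dirichlet condition is imposed. Our recovery sequences do not preserve boundary values. We also do not claim that all states of bounded energy are injective for finite $k$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Adding a constant, we may assume that $W$ and all $W_{\eps_1}$ are nonnegative.

{\bf (i) Lower bound.}
After passing to a subsequence, we may assume that $E_k(y_k)$ has a finite limit and that $\nabla y_k$ generates a Young measure $(\nu_x)$; see \cite{Mu} for the standard facts used here. For $t>0$ and $\eps_1(k)\leq t$, \eqref{Wlower} and \eqref{Weps} bound $\int_\Omega\max\{t,\det\nabla y_k\}^{-q}\,dx$ independently of $t$ and $k$. Letting $k\to\infty$ and then $t\to0$, we see that $\nu_x$ is concentrated on $\{\det F>0\}$ for a.e.\ $x$.

If $\chi\in C_c(\{\det F>0\})$ and $0\leq\chi\leq1$, then $W_{\eps_1(k)}\geq\chi W-\eps_1(k)$ for large $k$, by \eqref{Weps}. Passing to the limit and letting $\chi$ increase to $1$, we obtain
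\begin{align*}
 \liminf_{k\to\infty}\int_\Omega W_{\eps_1(k)}(x,\nabla y_k)\,dx&\geq\int_\Omega\int W(x,F)\,d\nu_x(F)\,dx\\
 &\geq\int_\Omega W(x,\nabla y)\,dx .
\end{align*}
The last step is Jensen's inequality, since $W$ is polyconvex and the minors of $\nabla y_k$ converge weakly in $L^{p/d}$ to those of $\nabla y$. In particular, $\det\nabla y>0$ a.e.

The other terms of $E_k$ are nonnegative, so it remains to prove \eqref{CN}. If $\eps_2(k)>0$ for infinitely many $k$, this follows from Theorem~\ref{thm:pen}, because the penalty terms are bounded and $\beta>0$. Otherwise, $y_k$ satisfies \eqref{CN} for large $k$, and as in \cite{CN}, uniform convergence gives
\[
 \int_\Omega\det\nabla y\,dx\leq\limsup_{k\to\infty}|y_k(\Omega)|\leq|y(\overline\Omega)|=|y(\Omega)| .
\]

{\bf (ii) Recovery sequence.}
If $E(y)=\infty$, then by (i), any sequence $y_k\in Y_{h(k)}$ converging strongly to $y$ will do. One exists by \eqref{FE} and the density of smooth maps.

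Next, let $z$ be a diffeomorphism near $\overline\Omega$. Let $z_h$ be given by \eqref{FE} for a smooth extension of $z|_{\overline\Omega}$, and put $z_0:=z$. By compactness, there is $\lambda>0$ such that $\det\nabla z\geq2\lambda$ and $|z(x)-z(\tilde x)|\geq2\lambda|x-\tilde x|$ on $\overline\Omega$. On a Lipschitz domain, the norm of $W^{1,\infty}$ controls the Lipschitz constant. For small $h$, $z_h$ therefore satisfies both inequalities with $\lambda$ in place of $2\lambda$. Then $z_h$ satisfies \eqref{CN}, and the integrand of \eqref{penalty} vanishes identically if $0<\eps_2\leq\lambda$. Moreover, $E^{reg}_{\sigma(k)}(z_{h(k)})\to0$ by \eqref{FE}. Using $W_{\eps_1}\leq W+\eps_1$, \eqref{Wupper} and dominated convergence, we get
\begin{equation}\label{smoothrec}
 \limsup_{k\to\infty}E_k(z_{h(k)})\leq E(z).
\end{equation}

Finally, let $E(y)<\infty$. Since \eqref{exponents} means that $\frac2p+\frac1q\leq1$, H\"older's inequality and \eqref{Wlower} give $|\nabla y|^2/\det\nabla y\in L^1(\Omega)$. By Lemma~\ref{lem:inj}, $y$ is injective. Corollary~\ref{cor:approx} with $\psi(t)=t^{-q}$ provides diffeomorphisms $f_j$ near $\overline\Omega$ such that
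\begin{equation}\label{dense}
 f_j\to y\ \text{ in }W^{1,p}\quad\text{and}\quad E(f_j)\to E(y),
\end{equation}
the latter by \eqref{Wupper} and Vitali's theorem. Apply \eqref{smoothrec} to $z=f_j$, and let $y_k:=(f_{j(k)})_{h(k)}$ with $j(k)\to\infty$ sufficiently slowly. Then $y_k\to y$ in $W^{1,p}$, $\limsup_kE_k(y_k)\leq E(y)$, and $y_k$ is bi-Lipschitz with vanishing penalty for large $k$. The opposite inequality follows from (i).
\end{proof}

\begin{cor}[convergence of minimizers]\label{cor:min}
Suppose that \eqref{Wupper} and \eqref{exponents} hold. Let $G:W^{1,p}(\Omega;\RR^2)\to\RR$ be weakly sequentially continuous with $G(y)\geq-C(1+\|y\|_{W^{1,p}})$, for instance a linear force term, and let $X:=\{y\in W^{1,p}\mid\int_\Omega y\,dx=0\}$. Then, with $E_k$ as in Theorem~\ref{thm:main},
\[
 \lim_{k\to\infty}\inf_X\,(E_k+G)=\min_X\,(E+G).
\]
If $y_k\in X$ and $(E_k+G)(y_k)$ tends to this value, a subsequence converges weakly to a minimizer of $E+G$ in $X$. Moreover, there is no Lavrentiev gap: the minimum equals the infimum over all $y\in X$ which are diffeomorphisms near $\overline\Omega$.
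\end{cor}

\begin{proof}
By \eqref{Wlower}, \eqref{Weps} and Poincar\'e's inequality, the functionals $E_k+G$ are equi-coercive on $X$. Subtracting mean values changes neither $E_k$ nor $E$, so recovery sequences can be chosen in $X$. The first two assertions are then the usual consequences of Theorem~\ref{thm:main}, and the last one follows from \eqref{dense}.
\end{proof}

We finish by showing that the bound on $q$ in \eqref{exponents} is needed. The mechanism, two strips which are pinched to a point and cross there, is that of Almi, Kr\"omer and Molchanova \cite{AKM}.

\begin{prop}[the exponent is sharp]\label{prop:sharp}
Let $\Omega=(-1,5)\times(-1,1)$, $p>2$ and $0<q<p/(p-2)$, and suppose that \eqref{Wupper} holds. Let $Y_h$ be spaces of continuous piecewise affine elements and $0<h(k)\to0$. Then there are a map $y$ with $E(y)<\infty$ and positive parameters $\eps(k)\to0$ such that $E^{h(k)}_{\eps(k),0}(y_k)\to\infty$ whenever $y_k\rightharpoonup y$ in $W^{1,p}$.
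\end{prop}

\begin{proof}
Choose $a\in(1-\frac1p,1)$ with $(2a-1)q<1$, and let
\begin{gather*}
 u(x):=|x_1|^a\big(\operatorname{sign}x_1,\tfrac{x_2}2\big),\qquad Q(z_1,z_2):=(z_2,-z_1),\\
 \theta:=-\tfrac\pi2+\tfrac{3\pi}4(x_1-1),\\
 y(x):=\begin{cases}u(x)&\text{if }x_1\leq1,\\
 (1,1)+(1-\frac{x_2}2)(\cos\theta,\sin\theta)&\text{if }1\leq x_1\leq3,\\
 Qu(x_1-4,x_2)&\text{if }x_1\geq3 .\end{cases}
\end{gather*}
The map $y$ is continuous, and it is injective outside the segments $\{x_1=0\}$ and $\{x_1=4\}$. Since $|\nabla u|\leq C|x_1|^{a-1}$ and $\det\nabla u=\frac a2|x_1|^{2a-1}$, we have $E(y)<\infty$. The disjoint segments $[-\frac12,\frac12]\times\{0\}$ and $[\frac72,\frac92]\times\{0\}$ are mapped onto pieces of the two coordinate axes which cross at the origin. Such a crossing is stable under uniform perturbations. Hence there is $r>0$ such that no continuous $z$ with $\|z-y\|_{L^\infty}\leq r$ is injective.

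Fix $k$. We claim that for all sufficiently small $\eps$, $E^{h(k)}_{\eps,0}>k$ on the compact set $\{z\in Y_{h(k)}\mid\|z-y\|_{L^\infty}\leq r\}$. Otherwise, Theorem~\ref{thm:main}~(i), applied with $h=0$, yields an element $z$ of this set with $E(z)\leq k$. Being piecewise affine with positive determinant, $z$ has bounded distortion, and it is injective by Lemma~\ref{lem:inj}. This contradiction proves the claim. Choose $\eps(k)\to0$ accordingly. As weak convergence in $W^{1,p}$ implies uniform convergence, the assertion follows.
\end{proof}

\begin{rem}
The arXiv version of \cite{AKM} also states a planar example for $q=p/(p-2)$, which would contradict Lemma~\ref{lem:inj}. However, for the map proposed there in this case, $(\det\nabla y)^{-q}$ behaves like $|x_1|^{-1}\big|\log|x_1|\big|^{3q}$ near $x_1=0$, so that its energy is infinite.
\end{rem}

\end{document}
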